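\documentclass{amsart}
\usepackage{amssymb,enumitem}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Restricted projections to planes]{Restricted projections to planes and the Kakeya problem for curves in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp restricted projection theorem for every real-analytic family of linear maps $\R^d\to\R^2$. In particular, a connected analytic submanifold of $\G(d,2)$ satisfies Marstrand's theorem for all Borel sets if and only if it is not contained in a Schubert divisor. The main step is a Kakeya estimate for polynomial curves of arbitrary degree in $\R^3$: curved tubes are essentially disjoint unless too many of them lie in a semialgebraic set.
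\end{abstract}

\maketitle

\section{Introduction}

Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, building on Orponen and Shmerkin \cite{OS}, proved Marstrand-type theorems for families of planes that keep away from Schubert divisors at most locations and scales. A smooth curve in $\G(d,2)$ never does so. They record as open the problem of deciding which curves in a Grassmannian satisfy such a theorem, polynomial curves included. We solve this problem for analytic families of two-dimensional planes, in every ambient dimension, in Theorems \ref{thm:marstrand} and \ref{thm:sharp}.

\subsection{Restricted projections}

Let $\Pi_V$ be the orthogonal projection onto $V\in\G(d,m)$. Marstrand's theorem is known along non-degenerate curves of lines and of hyperplanes. More generally, Gan, Guo and Wang \cite{GGW} proved it for the osculating $m$-planes of a non-degenerate curve. When $1<m<d-1$, osculating planes form a very small class of curves in $\G(d,m)$. Du \cite{Du} conjectured a general criterion and obtained partial results in $\G(4,2)$, and generic surfaces in $\G(4,2)$ are treated in \cite{CSWZ}.

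There is one evident obstruction. For $W\in\G(d,d-2)$, let
\[
\mathcal S_W=\{V\in\G(d,2):V\cap W\ne\{0\}\}
\]
be the corresponding Schubert divisor. Every $V\in\mathcal S_W$ projects the plane $W^\perp$ into a line. Our first result says that there is no other obstruction.

\begin{theorem}\label{thm:marstrand}
Let $d\ge3$, and let $\Sigma\subset\G(d,2)$ be a connected real-analytic submanifold that is not contained in a Schubert divisor. For every Borel set $E\subset\R^d$,
\[
\hdim\Pi_V(E)=\min\{\hdim E,2\}\quad\text{for almost every }V\in\Sigma.
\]
\end{theorem}

When there are linear obstructions, they determine the optimal bound. Let $\Omega$ be a connected open subset of a Euclidean space, and let $(\pi_t)_{t\in\Omega}$ be a real-analytic family of linear maps on $\R^d$. For a subspace $L\subset\R^d$, put $\rk L=\max_t\dim\pi_t(L)$.

\begin{theorem}\label{thm:sharp}
If the maps $\pi_t$ take values in $\R^2$, then for every Borel set $E\subset\R^d$,
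\[
\hdim\pi_t(E)\ge\min_L\bigl\{\rk L+(\hdim E-\dim L)_+\bigr\}\quad\text{for almost every }t\in\Omega.
\]
\end{theorem}

This is sharp for every family and every value of $\hdim E$. Indeed, one can take a subset of a minimizing $L$, or the product of $L$ with a self-similar subset of $L^\perp$. The theorem also gives information for larger targets.

\begin{corollary}\label{cor:higher}
Let the maps $\pi_t$ take values in $\R^m$, and suppose that $\rk L=2$ for every two-dimensional $L$. For every Borel set $E\subset\R^d$, we have $\hdim\pi_t(E)\ge\min\{\hdim E,2\}$ for almost every $t$.
\end{corollary}

The full problem for $m\ge3$ is not settled here, and we only consider Lebesgue measure on the parameters.

\subsection{Kakeya estimates for curves}

Each $X\in E$ traces a curve $t\mapsto(t,\pi_tX)$ in $\R^3$, and the projections of $E$ are the slices of the union of these curves. This leads to a Kakeya problem.

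A \emph{$\delta$-tube of degree $k$} is a set $\{(t,y)\in[0,1]\times\R^2:|y-\gamma(t)|\le\delta\}$, where $\gamma\colon\R\to\R^2$ is a polynomial of degree at most $k$ with coefficients in $[-1,1]$. Separation of directions does not prevent curved tubes from crowding near an algebraic surface \cite{Bo,Wi}. The natural hypothesis is therefore a form of the polynomial Wolff axiom of Guth and Zahl \cite{GZ}. A semialgebraic set has \emph{complexity at most $K$} if it is described by at most $K$ polynomials of degree at most $K$.

\begin{theorem}\label{thm:kakeya}
For all $k\ge1$ and $\e>0$ there are $K,\eta>0$ such that the following holds for all small $\delta$. Let $\mathbb T$ be a family of $\delta$-tubes of degree $k$ such that
\begin{equation}\label{eq:wolff}
\#\{T\in\mathbb T:|T\cap\Sigma|\ge|T|/2\}\le\delta^{-2-\eta}|\Sigma|
\end{equation}
for every semialgebraic $\Sigma\subset\R^3$ of complexity at most $K$. If $Y(T)\subset T$ and $|Y(T)|\ge\delta^\eta|T|$, then
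\[
\Bigl|\bigcup_{T\in\mathbb T}Y(T)\Bigr|\ge\delta^{\e}\sum_{T\in\mathbb T}|T|.
\]
\end{theorem}

Up to small powers of $\delta$, condition \eqref{eq:wolff} is also necessary for the conclusion to hold for all subfamilies of $\mathbb T$.

Straight tubes with separated directions satisfy \eqref{eq:wolff}, by Katz and Rogers \cite{KR}. Thus the case $k=1$ contains the Kakeya set conjecture in $\R^3$, which is a theorem of Wang and Zahl \cite{WZ2}. Recent manuscripts of OpenAI \cite{OA} treat the Kakeya maximal conjecture in $\R^3$ and the set conjecture in $\R^4$, and a further one is reported in \cite{Ku} to imply the Kakeya conjecture in all dimensions. All these Kakeya statements concern straight lines, and we use none of them.

\subsection{Proof strategy}

We use two external results: Zahl's estimate for polynomial graphs in the plane \cite{Za}, and a dot product theorem of Wang and Zahl \cite{WZ1}.

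Write the points of $\R^3$ as $(t,x,z)$. Choose a scale $\rho$ such that the union of the curves is essentially full in the $z$-direction below $\rho$, but not just above it. A \emph{ribbon} is the vertical $\rho$-neighborhood of an algebraic graph over a curved strip in the $(t,x)$-plane, filled by the curves that it contains. Ribbons over time intervals of length $\delta$ are trivially disjoint. We let the intervals grow to length $\delta^b$ and follow the least possible overlap $\delta^{-M(b)}$. The goal is $M(0)=0$.

If ribbons overlap substantially, then they cross, and this bounds their degree. It follows that $M$ is Lipschitz wherever it is positive. Suppose that $M'(b)<0$ at a typical $b$. Then two transverse families of nearly parallel curves cover the same set. By Proposition \ref{prop:two}, such families either lie on common polynomial graphs or fill the $z$-direction. The second alternative is excluded by the choice of $\rho$. The first produces wider ribbons with less overlap, which is a contradiction.

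The use of dot products to exclude Heisenberg-type examples is due to Wang and Zahl \cite{WZ1}. Ribbons are a curved version of the grains of Katz, {\L}aba and Tao \cite{KLT}. Passing to scales where a multi-parameter branching function is almost linear is in the spirit of Cohen, Pohoata and Zakharov \cite{CPZ}.

\subsection{Notation}

We let $\delta$ run through a sequence tending to $0$. We write $A\lessapprox B$ for $A\le\delta^{-o(1)}B$, and $A\approx B$ for $A\lessapprox B\lessapprox A$. For $a\in\R$, $[v]_a$ is the cube of the $\delta^a$-grid containing $v$. For a polynomial $g$ of bounded degree on an interval, $[g]_a$ is its cell in a partition into cells of size $\delta^a$ in the supremum norm. Constants $C$ may depend on the degrees of the functions involved.

\section{Entropy and planar estimates}

\subsection{Regular random variables}

The following conventions handle the pigeonholing. They are an elementary version of coarse dimension \cite{Hr}.

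A \emph{random variable} is a sequence of random variables, one for each $\delta$, taking $\delta^{-O(1)}$ values. To \emph{refine} is to pass to a subsequence and condition on an event of probability $\gtrapprox1$. We call $A$ \emph{regular}, with \emph{entropy} $\HH(A)=h$, if it takes $\lessapprox\delta^{-h}$ values, each with probability $\lessapprox\delta^h$. Refinement preserves regularity and entropy.

By dyadic pigeonholing and a diagonal argument, all tuples from a countable family of variables become regular after one refinement. We always assume that this has been done. Real scale parameters are covered by rational approximation. We also refine without comment to discard events of probability $o(1)$ and to fix the dyadic sizes of random quantities.

The number $\HH(A)$ is the limit of the Shannon entropy divided by $\log(1/\delta)$. Hence the conditional entropy $\HH(A|U)$ and the mutual information $\II(A;B|U)$ obey the usual rules. Given a typical value of $U$, the variable $A$ takes $\lessapprox\delta^{-\HH(A|U)}$ values, each with conditional probability $\lessapprox\delta^{\HH(A|U)}$.

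We say that $U$ \emph{determines} $A$ if $\HH(A|U)=0$. After refinement, $A$ is then a function of $U$. A \emph{copy of $A$ over $U$} is a variable $A'$, on an extension of the probability space, such that $A$ and $A'$ are independent and identically distributed given $U$. For copies over $(V,U)$,
\begin{equation}\label{eq:copies}
\II(V;A_1,\dots,A_j|U)\le j\,\II(V;A_1|U).
\end{equation}

Suppose that $U$ determines a set $Y$ of $\approx\delta^{-h}$ possible values of $A$. The \emph{defect of $A$ in $Y$ over $U$} is $h-\HH(A|U)$. If it vanishes, $A$ is \emph{free} in $Y$ over $U$. We use three immediate facts.
\begin{enumerate}[label=(E\arabic*)]
\item If the defect over $(U,V)$ is $e$, then $\II(A;V|U)\le e$. In particular, if $e=0$ and $(U,A)$ determines $V$, then $U$ determines $V$.
\item The defect does not increase if we cut $Y$ into equal cells, replace $Y$ by the cell containing $A$, and add this cell to $U$.
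\item If the defect is $e$ and $\sigma>0$, a subset of $Y$ that is determined by $U$ and has density $\delta^{e+\sigma}$ contains $A$ with probability $o(1)$.
\end{enumerate}

\subsection{Polynomial graphs in the plane}

\begin{theorem}[Zahl \cite{Za}]\label{thm:zahl}
Let $F$ be a bounded family of polynomials of degree at most $D$ on $[0,1]$, with $\lessapprox r/\delta$ members in each ball of radius $r\ge\delta$. Let $g^\delta$ be the $\delta$-neighborhood of the graph of $g$. Then
\[
\Bigl\|\sum_{g\in F}1_{g^\delta}\Bigr\|_{(D+1)/D}\lessapprox(\delta\,\#F)^{D/(D+1)}.
\]
\end{theorem}

\begin{lemma}\label{lem:planar}
Let $U$ determine an interval $J$. Let $g$ be a random polynomial of bounded degree, with $|g|\le\delta^{-O(1)}$ and $|g'|\lessapprox\delta^{a-10}$ on $J$. Suppose that $\tau$ has defect $e$ in $J\cap\delta^{10}\Z$ over $(g,U)$. Then there is $c\le a$ such that
\[
\HH\bigl([g(\tau)]_a\bigm|[g(\tau)]_c,\tau,U\bigr)\ge a-c-Ce,\qquad
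\HH\bigl([g]_c\bigm|[g(\tau)]_c,\tau,U\bigr)\le Ce.
\]
\end{lemma}

\begin{proof}
Choose $c\le a$ minimizing $m=\HH([g]_c|U)+a-c$, and put $h=\HH([g(\tau)]_a|\tau,U)$. Fix a typical $U$, and draw $\delta^{-m}$ independent samples of $g$. A ball of radius $\delta^{c'}\ge\delta^a$ contains $\lessapprox\delta^{c'-a}$ samples on average. By Chernoff's inequality, this holds for all balls simultaneously with high probability.

For a typical sample, the values of $\tau$ that occur with it have density $\gtrapprox\delta^e$. The corresponding parts of the graphs lie in a set whose vertical slices meet $\lessapprox\delta^{-h}$ intervals of length $\delta^a$. After rescaling, Theorem \ref{thm:zahl} and H\"older's inequality give $h\ge m-(D+1)e$. Now subtract $\HH([g(\tau)]_c|\tau,U)$ from both sides, and use $\HH([g]_c|U)\ge\HH([g]_c|\tau,U)$. This gives
\[
\HH\bigl([g(\tau)]_a\bigm|[g(\tau)]_c,\tau,U\bigr)\ge a-c+\HH\bigl([g]_c\bigm|[g(\tau)]_c,\tau,U\bigr)-Ce.
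\]
The left side is at most $a-c$, so both claims follow.
\end{proof}

\subsection{Rational functions on strips}

A \emph{strip} is a set
\[
S=\{(\tau,\xi):\tau\in I,\ |\xi-\gamma_S(\tau)|\le W\},
\]
where $I$ is an interval and $\gamma_S$ is a polynomial of degree at most $k$. \emph{Normalized coordinates} map it to $[0,1]\times[-1,1]$.

Let $\mathcal R_D$ consist of the functions $f=P(\tau,\xi)/q(\tau)$ with $\deg P,\deg q\le D$. Let $\|f\|_S$ be the median of $|f|$ on $S$, and define $\|f\|_I$ similarly for functions of $\tau$. By the Remez inequality, every fixed quantile of $|f|$ is comparable to $\sup_S|P|/\sup_I|q|$. In particular, the triangle inequality holds up to a constant. Moreover:
\begin{enumerate}[label=(R\arabic*)]
\item If $|f|\le r$ on a subset of $S$ of density $\alpha$, then $\|f\|_S\lesssim\alpha^{-C}r$.
\item If the zeros of $q$ are at distance at least $2\alpha|I|$ from $t\in I$, where $\alpha\le1$, then $|f|\lesssim\alpha^{-C}\|f\|_S$ for complex $|\tau-t|\le\alpha|I|$ and $|\xi-\gamma_S(\tau)|\lesssim W$. If $t$ has defect $e$ in $I$ over $f$, we may take $\alpha\gtrapprox\delta^e$, by (E3).
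\item A ball of radius $Kr$ in $\mathcal R_D$ is covered by $O(K^C)$ balls of radius $r$.
\end{enumerate}
To see (R3), fix a large constant number of equally spaced times. At all but $D$ of them, $|q|\gtrsim\sup_I|q|$. Among functions with the same exceptional times, evaluation at the other times and at $D+1$ equally spaced positions is bi-Lipschitz.

We write $[f]_{a,S}$ for a nearest point to $f$ in a fixed maximal $\delta^a$-separated subset of $\mathcal R_D$. By (R3), if $\|f-f'\|_S\lessapprox\delta^a$, then $[f]_{a,S}$ and $[f']_{a,S}$ determine each other.

\section{Two families of curves}

Consider a set in $\R^3$ that is a union of polynomial graphs over horizontal lines in the plane, and also a union of polynomial graphs over vertical lines. We show that it is a union of polynomial surfaces, unless its vertical fibers look one-dimensional at some scale. In this section the small parameter is $r$, and $\lessapprox$ refers to $r$. A set is \emph{dense} if its relative size is $\gtrapprox1$, and $|A|_\sigma$ denotes the $\sigma$-covering number.

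\begin{proposition}\label{prop:two}
Given $D\ge1$, $0\le\lambda<1$ and $\beta>0$, there is $\alpha>0$ such that the following holds for small $r$. For $u,v\in r\Z\cap[0,1]$, let $P_u,Q_v$ be polynomials of degree at most $D$, bounded by $1$ on $[0,1]$. Let $A_u,B_v\subset r\Z\cap[-1,1]$ have at most $n$ elements, and suppose that
\begin{equation}\label{eq:sparse}
|A_u\cap J|_\sigma\le r^{-\alpha}(|J|/\sigma)^\lambda\quad\text{for all intervals $J$ and }r\le\sigma\le|J|.
\end{equation}
Call $(u,v,h)$ an \emph{incidence} if $h\in A_u$ and $\dist(P_u(v)+h-Q_v(u),B_v)\le r^{1-\alpha}$.

Then there are at most $r^{-\beta}n$ polynomials $g(u,v)$, of degree at most $D$ in each variable and bounded by $r^{-\beta}$ on $[0,1]^2$, such that all but $r^{\alpha-2}n$ incidences satisfy
\[
\sup_{v'\in[0,1]}|P_u(v')+h-g(u,v')|\le r^{1-\beta}\quad\text{for one of these $g$.}
\]
\end{proposition}

The proof reduces to the following theorem, which rests on the radial projection estimates of Orponen, Shmerkin and Wang \cite{OSW}.

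\begin{theorem}[{Wang--Zahl \cite[\S5]{WZ1}}]\label{thm:dot}
For every $\e>0$ there is $\eta>0$ such that the following holds for small $r$. Let $F,G$ be $r$-separated subsets of the unit disc, each with at most $r^{-\eta}\sigma/r$ points in any disc of radius $\sigma\ge r$. Let $\mathcal H\subset F\times G\times G$ have at least $r^{\eta-3}$ elements. Then either the $r$-neighborhood of some line contains $r^{\e-1}$ points of $G$, or there are $\sigma\ge r$ and an interval $J$ with $|J|\ge r^{-\eta}\sigma$ such that
\[
\bigl|J\cap\{a\cdot(b_1-b_2):(a,b_1,b_2)\in\mathcal H\}\bigr|_\sigma\ge(|J|/\sigma)^{1-\e}.
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:two}]
We argue along a sequence with $\alpha,r\to0$. It suffices to show that, if there are $\gtrapprox r^{-2}n$ incidences, then one polynomial $|g|\lessapprox1$ fits $\gtrapprox r^{-1}$ pairs $(u,h)$ to within $r^{1-o(1)}$. We can then delete these pairs and repeat, since there are only $O(n/r)$ pairs.

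Extend the data to real $u,v$ by rounding. All identities below hold up to errors $\lessapprox r$. Put $\Phi(u,v)=P_u(v)-Q_v(u)$. Two sets \emph{overlap} if $\gtrapprox n$ points of one are within distance $\lessapprox r$ of the other. Thus $A_u+\Phi(u,v)$ overlaps $B_v$ for all $(u,v)$ in a dense set $\mathcal E$. A function of two variables is \emph{split} if it is a function of the first plus a function of the second. We will show that $\Phi$ is split on a dense subset of $\mathcal E$.

\smallskip\noindent\textbf{Step 1: symmetries.}
By Cauchy--Schwarz, if a dense part of a family of sets overlaps a fixed set of size at most $n$, then a dense set of pairs from that part overlap each other. Apply this first in $u$ and then in $v$. We find $u_0,v_0$ such that, on a dense subset of $\mathcal E$,
\[
\Phi(u,v)-\Phi(u_0,v)-\Phi(u,v_0)+\Phi(u_0,v_0)\in\Sym:=\{y:A_{u_0}+y\text{ overlaps }A_{u_0}\}.
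\]
The $o(1)$ implicit in $\Sym$ may change from line to line. The same argument gives a \emph{doubling rule}: if $\Psi(\omega,\omega')\in\Sym$ on a dense set, then $\Psi(\omega_1,\omega')-\Psi(\omega_2,\omega')\in\Sym$ for a dense set of triples, with both $(\omega_i,\omega')$ in the original set.

Given a finite $Y\subset\Sym$, there is $h\in A_{u_0}$ such that $h+y$ is near $A_{u_0}$ for a dense set of $y\in Y$. So \eqref{eq:sparse} implies
\begin{equation}\label{eq:sym}
|\Sym\cap J|_\sigma\lessapprox(|J|/\sigma)^\lambda.
\end{equation}

\smallskip\noindent\textbf{Step 2: linearization.}
Double several times in each variable. Then freeze all the new variables except $D$ of the $u$'s and $D$ of the $v$'s that carry a plus sign. We obtain a dense set of $(\mathbf u,\mathbf v)\in[0,1]^{2D}$, with every $(u_i,v_j)\in\mathcal E$, on which
\[
T=\sum_{i,j=1}^D\Phi(u_i,v_j)
\]
belongs to $\Sym$ after adding a split function. Fix the orderings of the $u_i$ and of the $v_j$, and use the power sums $\mathbf x=(\sum_iu_i^l)_{l=1}^D$ and $\mathbf y=(\sum_jv_j^l)_{l=1}^D$ as coordinates. These changes of variables are injective with Vandermonde Jacobians, so they preserve density. Up to a split function,
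\[
T=\mathbf P(\mathbf x)\cdot\mathbf y-\mathbf x\cdot\mathbf Q(\mathbf y)
\]
with bounded $\mathbf P,\mathbf Q$.

For a dense set of pairs of lines $\mathbf x_0+s\mathbf e$ and $\mathbf y_0+s'\mathbf e'$, our set is dense in $(s,s')\in[0,1]^2$. On such a pair, $T=s'\varphi(s)-s\psi(s')$ up to a split function. Doubling twice more,
\[
(s_1'-s_2')(\varphi(s_1)-\varphi(s_2))-(s_1-s_2)(\psi(s_1')-\psi(s_2'))\in\Sym
\]
for a dense set of quadruples. Fix $s_2$ and pass to suitably shifted $r$-grids. The left side is $a\cdot(b_1-b_2)$, where $a$ ranges over a translate of the graph of $\varphi$, and $b_1,b_2$ range over the rotated graph of $\psi$. We keep only those $s'$ that belong to a dense set of pairs $(s,s')$. By \eqref{eq:sym}, the second alternative of Theorem \ref{thm:dot} fails for every $\e<1-\lambda$. So $\psi$ is affine on a dense part of our set of pairs. By the same argument we may assume that $\varphi$ is affine too.

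Now $T=\kappa ss'$ up to a split function. Doubling shows that $\Sym$ contains a dense subset of an interval of length $|\kappa|$. By \eqref{eq:sym}, $|\kappa|\lessapprox r$. Thus $T$ is split on a dense subset of each of our pairs of lines.

By Cauchy--Schwarz and integration over the lines,
\[
T(\mathbf x_1,\mathbf y_1)-T(\mathbf x_1,\mathbf y_2)-T(\mathbf x_2,\mathbf y_1)+T(\mathbf x_2,\mathbf y_2)=0
\]
for a dense set of quadruples whose four pairs lie in our set. Here we use that two random points of a random line have joint density $\lessapprox1$ once $|s_1-s_2|\gtrapprox1$. Fix $\mathbf x_2,\mathbf y_2$, return to the coordinates $(\mathbf u,\mathbf v)$, and freeze all of them except $u_1,v_1$. This shows that $\Phi(u,v)=\Phi_1(u)+\Phi_2(v)$ on a dense set $\mathcal E'\subset\mathcal E$.

\smallskip\noindent\textbf{Step 3: interpolation.}
By H\"older's inequality, there are $v_0,\dots,v_D$, at mutual distances $\gtrapprox1$, such that $(u,v_i)\in\mathcal E'$ for all $i$ and a dense set of $u$. There is $h'\in B_{v_0}$ such that, for a dense set of these $u$, some $h_u\in A_u$ satisfies $h_u+\Phi(u,v_0)=h'$. Then
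\[
P_u(v_i)+h_u=Q_{v_i}(u)+h'+\Phi_2(v_i)-\Phi_2(v_0),\qquad 0\le i\le D.
\]
The right sides are bounded polynomials in $u$. Lagrange interpolation in $v$ gives $g$.
\end{proof}

\section{The structure of a union of curves}

\subsection{Sheets and ribbons}

Let $\gamma^0$ be a random polynomial map $[0,1]\to\R^2$ of degree at most $k$ with bounded coefficients. It may carry a label, so that curves can be repeated. Let $t$ be free in $[0,1]\cap\delta^{10}\Z$ over $\gamma^0$. Add to the first coordinate an independent constant, uniform in $[0,\delta]\cap\delta^{10}\Z$, and call the result $\gamma=(\gamma_1,\gamma_2)$. We regard $\gamma^0$ as part of $\gamma$. Put $z=\gamma_2(t)$, and let $x$ be $\gamma_1(t)$ rounded to $\delta^{10}\Z$. Errors at this very fine scale will be negligible.

The function
\[
\phi(a)=a-\HH([z]_a|t,x)
\]
is non-decreasing and Lipschitz, and $\phi(a)=a$ for $a\le0$. Call $a$ \emph{good} if $\phi(c)<\phi(a)$ for all $c<a$. Fix $\theta>0$. If $\phi(1)\le\theta$, put $a_0=0$. Otherwise choose $a_0\in(0,1)$ with $\phi'(a_0)>0$ and $\phi(1)-\phi(a_0)\le\theta$; this $a_0$ is good. Set
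\[
\rho=\delta^{a_0},\qquad p=(t,x,[z]_{a_0}).
\]

Let $I_b=[t]_b$. Let $S_{w,b}$ consist of $I_b$ and the cell $[\gamma_1|_{I_b}]_w$. We identify it with a strip of length $\delta^b$ and width $O(\delta^w)$. For $\sigma\ge0$, elementary estimates for polynomials give:
\begin{enumerate}[label=(S\arabic*)]
\item $(t,S_{w,b})$ determines $S_{w',b'}$ if $w'\le w$ and $b'\ge b$;
\item $S_{w+k\sigma,b}$ determines $S_{w,b-\sigma}$;
\item $(t,x,S_{w,b})$ determines $S_{w+\sigma,b+\sigma}$;
\item $\HH(S_{w+\sigma,b}|S_{w,b})\le(k+1)\sigma$.
\end{enumerate}
The number of strips through a typical point is measured by
\[
N(w,b)=\HH(S_{w,b}|p).
\]
This function is non-decreasing in $w$, non-increasing in $b$, and $k(k+1)$-Lipschitz in each variable. Also $N(1,1)=0$. Call $(w,b)$ \emph{active} if $N(w+\sigma,b)>N(w,b)$ for all $\sigma>0$.

\begin{definition}
Let $w,b\in[0,1]$. A \emph{sheet} of type $(w,b)$ and degree $D$ is a random variable $Z$ that determines $S_{w,b}$ and a function $f\in\mathcal R_D$ with
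\begin{equation}\label{eq:sheet}
\|\gamma_2-f(\cdot,\gamma_1)\|_{I_b}\lessapprox\rho.
\end{equation}
Its \emph{cost} is $\HH(Z)+(20-w-b)-\HH(p)$. It is a \emph{ribbon} if $t$ is free in $I_b$ over $(\gamma,Z)$, and $(t,x)$ is free in $S_{w,b}$ over $Z$.
\end{definition}

A strip $S_{w,b}$ contains $\approx\delta^{w+b-20}$ grid points. So the cost compares the total size of the sheets with the size of the union of the curves. A ribbon of type $(w,b)$ restricts to one of type $(w,b')$ for each $b'\ge b$. The \emph{trivial ribbon}, of type $(1,b)$, is $Z=(\gamma^0,I_b)$ with $f=\gamma_2$.

\begin{theorem}\label{thm:structure}
After extension and refinement, there is a ribbon $Z$ of some type $(w,0)$ such that
\begin{equation}\label{eq:structure}
\HH(Z)+(1-w)+(1-a_0)\le\HH([\gamma^0(t)]_1|t)+2\theta,
\end{equation}
and such that $|f(t,\xi)-z|\lessapprox\rho$ whenever $|\xi-x|\lesssim\delta$.
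\end{theorem}

\subsection{Basic properties}

\begin{lemma}\label{lem:fill}
Suppose that $U$ determines $S_{w,b}$, and that $t$ is free in $I_b$ over $(\gamma,U)$. There is $c\in[w,10]$ such that $(t,x,U)$ determines $S_{c,b}$, and $(t,x)$ is free in $S_{c,b}$ over $(U,S_{c,b})$. If $(w,b)$ is active and $(p,S_{w,b})$ determines $U$, then $c=w$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:planar} with $g=\gamma_1$ and $a=10$, and replace $c$ by $\max\{c,w\}$. Under the last hypothesis, $N(c,b)\le N(w,b)$.
\end{proof}

From now until \S\ref{s:conclusion}, assume $a_0>0$. We first show that a filled graph is determined by any of its points.

\begin{lemma}\label{lem:det}
Let $S=S_{w,b}$, and let $f\in\mathcal R_D$ be random with $\|f\|_S\le\delta^{-1}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $f$ belongs to a ribbon of type $(w,b)$, and that $a\le a_0$ is good. Then $(t,x,[z]_a,S)$ determines $[f]_{a,S}$. If $J=[x]_{w'}$ with $w\le w'\le1$, then $(t,x,[z]_a)$ determines $[f(t,\cdot)|_J]_a$.
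\item Suppose that $f$ is a polynomial, and that $U$ determines $S$ and a function $f_0$. Suppose that $(t,x)$ has defect at most $e$ in $S$ over $(U,f)$, and that $|z-(f_0+f)(t,x)|\le\delta^{-e}\rho$. If $e$ is small, then $\HH([f]_{a_0,S}|p,U)\le Ce$, where $C$ also depends on $\phi'(a_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (ii). In normalized coordinates $(\tau,\xi)$ on $S$, let $f$ have degree less than $n$. Let $y$ be the value of $\xi-\tau^n$ at our random point, rounded to $\delta^8\Z$. Put $g(\tau)=f(\tau,y+\tau^n)$. The exponents $i+nj$ with $i<n$ are distinct, so $f\mapsto g$ is bi-Lipschitz, uniformly in $y$.

The time $t$ has defect at most $e$ over $(f,U,y)$. So does $x$ over $(f,U,y,t)$, in the interval specified by $(y,t)$. Apply Lemma \ref{lem:planar} to $g$ with $a=a_0$. By (E1), conditioning also on $x$ changes its first conclusion by at most $e$. Given $(t,x,U)$, the value $g(\tau)$ is a known translate of $z$, up to $\delta^{-e}\rho$. Hence
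\[
a_0-c-Ce\le\HH([z]_{a_0}|[z]_c,t,x)=a_0-c-(\phi(a_0)-\phi(c)).
\]
Since $\phi'(a_0)>0$, this forces $a_0-c\le Ce$. The second conclusion of Lemma \ref{lem:planar} now gives (ii).

If $e=0$, the same argument works for any good $a\le a_0$, and gives $c=a$. To prove the first claim of (i), restrict to $I_{b+\sigma}$. By (R2), $f$ is approximated there to within $\rho$ by a polynomial of degree $O(1/\sigma)$. By (R1) and (R3), returning to $S$ costs entropy $C\sigma$, where $C$ depends only on $D$ and $k$. Let $\sigma\to0$. For the second claim, apply Lemma \ref{lem:planar} in the same way to $g=f(t,\cdot)$, with $\tau=x$ and $U=(t,J)$.
\end{proof}

Lemma \ref{lem:det} would still allow two different ribbons to cross at every point. We rule this out next.

\begin{lemma}\label{lem:unique}
Let $f_1,f_2$ belong to ribbons of types $(w_1,b_1)$ and $(w_2,b_2)$, and let $w=\max\{w_1,w_2\}$. Then $|f_1(t,\cdot)-f_2(t,\cdot)|\lessapprox\rho$ on $J=[x]_w$.
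\end{lemma}

\begin{proof}
Put $g_i=f_i(t,\cdot)$, and suppose that $\sup_J|g_1-g_2|\approx\delta^{-\sigma}\rho$ with $\sigma>0$. Choose a good $a<a_0$ with $a_0-a$ small compared to $\sigma$. Since $|g_1-g_2|\lessapprox\rho$ at $x$, the Remez inequality provides $w'\ge w+a_0-a$ such that $g_1-g_2$ has both supremum and oscillation $\approx\delta^a$ on $J'=[x]_{w'}$.

Let $\bar g$ be a fixed representative of $[g_1|_J]_a$. By Lemma \ref{lem:det}, it is determined by $(t,x,[g_1|_{J'}]_a)$. Since $x$ is free in $J'$ over $(t,g_1,J')$, we may replace $x$ by $J'$, by (E1). Hence $(t,J',g_2)$ determines $\bar g$, and $x$ is free in $J'$ over $(t,J',g_2,\bar g)$.

On $J'$, the polynomial $g_1-\bar g$ is constant up to $O(\rho)$. So $g_2-\bar g$ has oscillation $\approx\delta^a$ there. Consider $V=[z-\bar g(x)]_{a_0}$. Computing it from $g_2$ gives $\HH(V|t,J',\bar g)\ge a_0-a$. Computing it from $g_1$ shows that $(t,J',g_1)$ determines $V$. By (E1),
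\[
\HH(V|t,J',\bar g)=\HH(V|t,x,\bar g)\le\HH([z]_{a_0}|[z]_a,t,x)<a_0-a.
\]
This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:sheets}
\begin{enumerate}[label=\textup{(\roman*)}]
\item A sheet of type $(w,b)$ and cost $m$ yields a ribbon of some type $(w',b)$ with $N(w',b)\le m$. If \eqref{eq:sheet} holds only with $\delta^{-\sigma}\rho$ in place of $\rho$, the same is true with $m+C\sigma$ in place of $m$.
\item If $f$ belongs to a ribbon of type $(w,b)$ and $S=S_{w,b}$, then $(S,[f]_{a_0,S})$ is a ribbon of cost $N(w,b)$. It is determined by $(p,S)$, and also by $(\gamma,I_b)$. We call it \emph{reduced}.
\item In \textup{(ii)}, if $w'\le w$ and $a\le a_0-C(w-w')$, then $(p,S_{w',b})$ determines $[f]_{a,S_{w',b}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If necessary, add to $f$ the $\rho$-rounding of the function $\gamma_2-f(\cdot,\gamma_1)$ of $\tau$. By (R3), this costs $C\sigma$. Replace the sheet by a copy $Z$ over $(\gamma,I_b)$. Then $t$ is free over $(\gamma,Z)$, so $|z-f(t,x)|\lessapprox\rho$ by (R2). Therefore
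\[
\HH(Z|p)=\HH(Z)+\HH(t,x|Z)-\HH(p)
\]
is at most the cost. Lemma \ref{lem:fill} gives $c$ with $N(c,b)\le\HH(Z|p)$. If $c\le1$, use the ribbon $(Z,S_{c,b})$. Otherwise use the trivial ribbon.

(ii) The reduced ribbon is determined by $(p,S)$, by Lemma \ref{lem:det}. The displayed identity then gives its cost, and (E1) shows that $(\gamma,I_b)$ determines it.

(iii) By (S3), $(p,S_{w',b})$ determines $S_{w,b+w-w'}$. Apply Lemma \ref{lem:det} on this shorter strip, and then (R1).
\end{proof}

\subsection{Overlap bounds the degree}

Our constructions will raise the degree of a ribbon. The next lemma brings it back down. As in the classical theorems on separate analyticity, regularity along two crossing curves gives regularity across them.

\begin{lemma}\label{lem:degree}
There is $D_0=D_0(k,\theta)$ such that, if a ribbon of type $(w,b)$ exists and $N(w,b)\ge\theta$, then there is one of the same type and of degree $D_0$.
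\end{lemma}

\begin{proof}
Let $b'$ be the smallest number with $N(w,b')=0$. Then $b'-b\ge\theta':=\theta/k(k+1)$. Expand
\[
f(\tau,\gamma_1(\tau)+\delta^w\xi)=\sum_lc_l(\tau)\xi^l,\qquad K_j=\max_{l\ge j}|c_l(t)|.
\]
We may assume that each $K_j$ either has a fixed dyadic size or is at most $\rho$. By (R1), $K_0\lessapprox1$. Since $t$ is free, $|c_l(t)|\approx\|c_l\|_{I_b}$. By (R2) and Cauchy's estimate,
\begin{equation}\label{eq:slow}
|c_l(\tau)-c_l(t)|\lessapprox\delta^{\theta'}|c_l(t)|\qquad(\tau\in I_{b'}).
\end{equation}

Take a copy $(\tilde\gamma,\tilde f)$ over $p$, with coefficients $\tilde c_l$. By Lemma \ref{lem:det}, $p$ determines $S'=S_{w,b'}$ and $[f]_{a_0,S'}$. So we may assume that the two curves have the same strip $S'$, and that $\|f-\tilde f\|_{S'}\lesssim\rho$.

The polynomial $\Delta=\delta^{-w}(\tilde\gamma_1-\gamma_1)$ is bounded on $I_{b'}$ and essentially vanishes at $t$. By (S2), $(w,b')$ is active. Thus, for every $\sigma>0$, the two curves are with high probability more than $\delta^{w+\sigma}$ apart somewhere on $I_{b'}$. So $\Delta(I_{b'})$ is an interval of length $\approx1$. On $I_{b'}$,
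\[
\Bigl|\tilde c_j-\sum_{l\ge j}\binom lj c_l\Delta^{l-j}\Bigr|\lessapprox\rho.
\]
Subtract the same relation at $t$, and use \eqref{eq:slow} for both curves. The polynomial $\sum_{l>j}\binom ljc_l(t)\xi^{l-j}$ is then $\lessapprox\delta^{\theta'}K_j+\rho$ on $\Delta(I_{b'})$. Hence
\[
K_{j+1}\lessapprox\delta^{\theta'}K_j+\rho,
\]
and $K_n\lessapprox\rho$ for $n=\lceil1/\theta'\rceil$. In other words, $f(t,\cdot)$ is within $\lessapprox\rho$ of a polynomial of degree less than $n$ across the strip.

Take $n$ copies $\gamma^{(1)},\dots,\gamma^{(n)}$ of $\gamma$ over $(t,Z)$. Their first coordinates at time $t$ are $\gtrapprox\delta^w$ apart. Let $f^*(\tau,\cdot)$ be the Lagrange interpolant through the points $\gamma^{(i)}(\tau)$. Then $f^*\in\mathcal R_{D_0}$ and $|z-f^*(t,x)|\lessapprox\rho$. By \eqref{eq:copies}, $(Z,\gamma^{(1)},\dots,\gamma^{(n)})$ is a ribbon with function $f^*$.
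\end{proof}

\subsection{The least overlap}

Go through the rational pairs $(w,b)$. Whenever some extension and refinement has a ribbon of type $(w',b)$ with $w'<w$, pass to it. After a diagonal argument, no further extension or refinement produces a new such pair. The functions $\phi$ and $N$ are unchanged.

Let $w(b)$ be the infimum of the $w$ for which a ribbon of type $(w,b)$ exists in some extension and refinement. For rational $b$, this infimum is approached in our fixed probability space. Set
\[
M(b)=N(w(b),b).
\]
Both $w$ and $M$ are non-increasing, and $M(1)=0$. By Lemma \ref{lem:sheets}, every sheet of type $(w,b)$ has cost at least $M(b)$.

\begin{lemma}\label{lem:lip}
The function $\max\{M,\theta\}$ is Lipschitz on $[0,1]$.
\end{lemma}

\begin{proof}
By monotonicity it suffices to consider rational $b$. We claim that there are ribbons of degree $D_0$ and type $(w,b)$ with $N(w,b)$ at most $\max\{M(b),\theta\}$ plus an arbitrarily small error. If $M(b)\ge\theta$, use Lemma \ref{lem:degree}. If $N(1,b)\le\theta$, use the trivial ribbon. Otherwise let $w$ be the largest number with $N(w,b)=\theta$, and take a reduced ribbon $Z$ of type $(w',b)$ with $N(w',b)<\theta$. By Lemma \ref{lem:fill}, $(Z,S_{w,b})$ is a ribbon of type $(w,b)$, and Lemma \ref{lem:degree} applies to it.

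Reduce such a ribbon and adjoin $S_{w,b-\sigma}$. By (S2) and (S4), the cost increases by at most $C\sigma$. By (R1), \eqref{eq:sheet} holds on $I_{b-\sigma}$ with $\delta^{-C\sigma}\rho$ in place of $\rho$. Lemma \ref{lem:sheets} gives $M(b-\sigma)\le\max\{M(b),\theta\}+C\sigma$.
\end{proof}

We also need the fine height to be nearly independent of the strip. Write $S^*_b=S_{w(b),b}$, and define
\[
\mathcal J(b,\e)=\II\bigl([z]_{a_0};S^*_{b-\e}\bigm|t,x,[z]_{a_0-\e},S^*_{b+\e}\bigr).
\]
The function $b\mapsto\HH([z]_{a_0}|t,x,[z]_{a_0-\e},S^*_b)$ is monotone with values in $[0,\e]$, and $\mathcal J(b,\e)$ is its increment over $[b-\e,b+\e]$. Hence $\int\mathcal J(b,\e)\,db\le2\e^2$. By the chain rule, $\mathcal J$ is monotone in $\e$. The Borel--Cantelli lemma along dyadic $\e$ gives
\begin{equation}\label{eq:J}
\mathcal J(b,\e)=o(\e)\quad\text{as $\e\to0$, for almost every $b$.}
\end{equation}

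\subsection{Gain at a typical scale}

\begin{proposition}\label{prop:gain}
$M(0)\le\theta$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{lem:lip}, there is $b_0\in(0,1)$ such that $M(b_0)>\theta$, the derivative $M'(b_0)$ exists and is negative, $w'(b_0)$ is finite, and \eqref{eq:J} holds. Put $w_0=w(b_0)>0$.

Let $\e>0$ be small. The symbols $O(\e)$ and $o(\e)$ refer to $\e\to0$, after $\delta\to0$. For each $b=b_0-O(\e)$ with $b\le b_0$, there is a reduced ribbon of degree $D_0$ and type $(w',b)$ with $w_0\le w'\le w_0+O(\e)$. To get it, restrict a ribbon from a nearby rational scale and apply Lemma \ref{lem:degree}. We will use three such ribbons $Z_i$, with types $(w_i,b_i)$ and functions $f_i$, where $b_3<b_2<b_1=b_0$.

\smallskip\noindent\textbf{Step 1: choice of scales.}
If $\sigma$ is a small enough multiple of $\e$, then (S2) gives
\[
N(w_0-\e,b_0)\le N(w_0-\e+k\sigma,b_0+\sigma)\le M(b_0+\sigma).
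\]
Let $w$ be the largest number with $N(w,b_0)=N(w_0-\e,b_0)$. Then $w\in[w_0-\e,w_0)$, the pair $(w,b_0)$ is active, and
\begin{equation}\label{eq:target}
N(w,b_0)\le M(b_0)-c_0\e
\end{equation}
with $c_0>0$ independent of $\e$. Put $S=S_{w,b_0}$ and $I=I_{b_0}$. Fix $\kappa\in(0,1)$ with $2\kappa|M'(b_0)|<c_0$. We will show that
\begin{equation}\label{eq:goal}
M(b_0+2\kappa\e)\le N(w,b_0)+o(\e),
\end{equation}
which contradicts \eqref{eq:target}.

Since $\phi'(a_0)>0$, each interval $[a_0-2C\e,a_0-C\e]$ contains a good number. So by Lemma \ref{lem:sheets}(iii) there is a good $a_1=a_0-O(\e)$ such that
\[
\Xi=(S,\bar f_1),\qquad\bar f_1=[f_1]_{a_1,S},
\]
is determined by $(p,S)$. Put $b_2=b_0-(a_0-a_1)$ and choose $Z_2$. Set
\[
\ell=(w_2-w)+(a_0-a_1)+2\e,\qquad r=\delta^\ell.
\]

Let $b'=b_2-\ell-\e$. We claim that $(w,b_3)$ is active for some $b_3=b_0-O(\e)$ with $b_3\le b'$. Put $\sigma=w(b'-\e)-w=O(\e)$. By (S3),
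\[
N(w,b'-\e-\sigma)\ge M(b'-\e)>M(b')\ge N(w,b').
\]
By (S2), the smallest $b_3$ with $N(w,b_3)=N(w,b')$ has the required properties. Choose $Z_3$, and put
\[
\Pi=S_{w,b_3}.
\]
Over $I_{b_2}$, the polynomials $\gamma_1$ with a given $\Pi$ differ by constants, up to errors $O(\delta^{w+\ell+\e})$. We think of $\Pi$ as a class of parallel curves.

\smallskip\noindent\textbf{Step 2: the class is almost independent of the point.}
We show that
\begin{equation}\label{eq:indep}
\II(\Pi;p|\Xi)=o(\e).
\end{equation}
Let $a_3=a_0-C\e$ with $C$ large, and put $\Xi_3=(\Pi,[f_3]_{a_3,\Pi})$. By Lemma \ref{lem:sheets}(iii), $(p,\Pi)$ determines $\Xi_3$. By Lemma \ref{lem:fill}, $(t,x)$ is free in $\Pi$ over $\Xi_3$. Hence it is free in $S$ over $(\Xi_3,I)$.

By Lemma \ref{lem:unique} and (R1), $\|f_1-f_3\|_S\lessapprox\delta^{a_3}$. So $(\Xi_3,I)$ determines $\Xi'=(S,[f_1]_{a_3,S})$. By (E1), $\II(\Pi;t,x|\Xi')=0$.

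Given $(t,x)$, each variable in the list $S^*_{b_3},\Pi,S,S^*_{b_0+\e}$ determines the next, by (S1) and (S3). Also, $(p,S)$ determines $\Xi'$, and $(t,x,\Xi')$ determines $[z]_{a_3}$. The chain rule gives
\[
\II(\Pi;[z]_{a_0}|t,x,\Xi')\le\mathcal J(b_0,O(\e))=o(\e).
\]
Thus $\II(\Pi;p|\Xi')=o(\e)$. Finally, $\Xi$ determines $\Xi'$ and is determined by $(p,\Xi')$. This proves \eqref{eq:indep}.

\smallskip\noindent\textbf{Step 3: parallel curves.}
Put $S_2=S_{w_2,b_2}$ and $\bar f_2=[f_2]_{a_1,S_2}$. The function $\gamma_2-\bar f_2(\cdot,\gamma_1)$ has norm $\lessapprox\delta^{a_1}$ on $I_{b_2}$. By (R2) and the choice of $b_2$, it is constant on $I$ up to $\lessapprox\rho$. So there is $h\in r\Z\cap[-1,1]$, determined by $(\gamma,I)$, such that
\begin{equation}\label{eq:parallel}
|\gamma_2-\bar f_2(\cdot,\gamma_1)-(\rho/r)h|\lessapprox\rho\quad\text{on }I.
\end{equation}

By Lemma \ref{lem:unique}, (R1) and (R2), we have $\|\bar f_1-f_2\|\lessapprox\delta^{a_1}$ and $\|\bar f_1-\bar f_2\|\lessapprox\delta^{a_1}$ on the short strip $S_{w_2,b_0}$. By Lemma \ref{lem:det}, $\bar f_2$ is determined by $(t,x,S_2)$ together with the $\delta^{a_1}$-rounding of $f_2$ on this short strip. The point $(t,x)$ is free in the short strip over $(Z_2,I)$, so by (E1) it can be replaced by $I$. Consequently,
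\begin{equation}\label{eq:f2}
(\Xi,S_2)\text{ determines }\bar f_2.
\end{equation}

\smallskip\noindent\textbf{Step 4: two families.}
Take a copy $(\gamma',\Pi',h')$ of $(\gamma,\Pi,h)$ over $(p,\Xi)$. By \eqref{eq:indep} and \eqref{eq:copies},
\begin{equation}\label{eq:indep2}
\II(\gamma,t;\Pi'|\Xi)=o(\e),\qquad\II(p;\Pi,\Pi'|\Xi)=o(\e).
\end{equation}
In particular, $t$ has defect $o(\e)$ in $I$ over $(\gamma,\Xi,\Pi')$. The same holds with the two curves exchanged.

Use the central curves of the strips $\Pi$ and $\Pi'$ to define coordinates
\[
y=\delta^{-w}(\xi-\gamma_\Pi(\tau)),\qquad y'=\delta^{-w}(\xi-\gamma_{\Pi'}(\tau)).
\]
Since $(w,b_0)$ is active, $\gamma_1-\gamma_1'$ has oscillation $\approx\delta^w$ on $I$. So $y-y'$ is a polynomial in $\tau$ with oscillation $\approx1$ on $I$. By (E3), its critical points and the poles of $\bar f_1,\bar f_2$ are at distance at least $\delta^{o(\e)}|I|$ from $t$. Thus $(y,y')$ are holomorphic coordinates on a complex ball of radius $\delta^{o(\e)}$ about our point. Relative to the normalized coordinates on $S$, their distortion is $\delta^{-o(\e)}$.

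Let $\Gamma$ be the square of side $\delta^{\kappa\e}$ in these coordinates that contains our point. We record with $\Gamma$ which of the at most $k$ local inverses is used. Put $U=(\Xi,\Pi,\Pi',\Gamma)$. Rescale $\Gamma$ to $[0,1]^2$, and let $(u,v)$ be the coordinates of our point, rounded to $r\Z$. The first coordinate is constant along $\gamma$ up to $O(r)$. The same is true of the second along $\gamma'$.

The pair $(U,u)$ determines $S_2$, and hence $\bar f_2$ by \eqref{eq:f2}. Consider $(r/\rho)(\bar f_2-\bar f_1)$ along the coordinate line $u$, as a function of $v$. It is holomorphic and at most $\delta^\e$ in modulus on a disc of radius $\delta^{-\kappa\e/2}$. So it is within $r$ of a polynomial $P_u$ whose degree $O(\ell/\kappa\e)$ is bounded independently of $\e$. By the choice of $\ell$, moving $u$ by $O(r)$ changes this function by $O(r)$. Therefore \eqref{eq:parallel}, and its analogue for $\gamma'$, give
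\begin{equation}\label{eq:incidence}
\frac r\rho\bigl(z-\bar f_1(t,x)\bigr)=P_u(v)+h=Q_v(u)+h'
\end{equation}
up to errors $\lessapprox r$. Here $P_u$ is a function of $(U,u)$, and $Q_v$ is a function of $(U,v)$. The first equality holds along the whole part of $\gamma$ over $3\Gamma$.

We claim that
\begin{equation}\label{eq:band}
\text{over $(U,u,h)$, the point $(t,x)$ has defect $o(\e)$ in the $u$-th band of $\Gamma$,}
\end{equation}
where the band is the set of points whose first coordinate rounds to $u$. For $t$, this follows from \eqref{eq:indep2}. For $x$, let $J=[x]_{w_1}$ and $\eta=(J,[f_1(t,\cdot)|_J]_{a_0})$. By Lemma \ref{lem:det}, $p$ determines $\eta$. Since $Z_1$ is a ribbon, $x$ is free in $J$ over $(t,\eta,\Xi)$. By \eqref{eq:indep2}, adding $(\Pi,\Pi')$ creates a defect $o(\e)$. Adding $(\Gamma,u)$ then confines $x$ to a subinterval on which $(f_1-\bar f_1)(t,\cdot)$ varies by $\lessapprox\rho$. Thus $h$ is now determined, and (E2) proves the claim.

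The variable $u$ has defect $o(\e)$ over $U$, because it is a coordinate along $\gamma'$. Write $\nu=\HH(h|u,U)$. From \eqref{eq:band} we get
\begin{equation}\label{eq:count}
\HH(u,v,h|U)=2\ell+\nu+o(\e).
\end{equation}
By \eqref{eq:incidence} and symmetry, $\HH(h'|v,U)=\nu+o(\e)$. By \eqref{eq:band} and (E1), conditioning on $(t,x)$ changes entropies of $h$ over $(u,U)$ by $o(\e)$. Given $(t,x,U)$, the height $h$ is a known rescaling of $z$. Hence, with $\lambda=1-\phi'(a_0)<1$,
\begin{equation}\label{eq:lambda}
\HH([h]_c|[h]_{c'},u,U)\le\lambda(c-c')+o(\e),\qquad0\le c'\le c\le\ell.
\end{equation}

\smallskip\noindent\textbf{Step 5: a wider sheet.}
Fix $\beta>0$ and a typical value of $U$. Let $A_u$ and $B_v$ be the sets of typical values of $h$ given $u$, and of $h'$ given $v$. They have at most $n=\delta^{-\nu-o(\e)}$ elements. By \eqref{eq:lambda}, they satisfy \eqref{eq:sparse} when $\e$ is small. By \eqref{eq:incidence}, $(u,v,h)$ is an incidence. By \eqref{eq:count}, each incidence has conditional probability at most $\delta^{-o(\e)}r^2/n$. So the exceptional incidences in Proposition \ref{prop:two} have probability $o(1)$.

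Let $\beta\to0$ slowly with $\e$. The coordinates on $\Gamma$ are polynomials in $(\tau,\xi)$. Undoing the rescaling, we obtain a random polynomial $g(\tau,\xi)$, of degree bounded independently of $\e$, such that
\[
\HH(g|U)\le\nu+o(\e),\qquad|\gamma_2-(\bar f_1+g)(\cdot,\gamma_1)|\le\delta^{-o(\e)}\rho\quad\text{on }I_{b_0+2\kappa\e}.
\]

Let $\Gamma$ contain $\approx\delta^{-A}$ grid points. By \eqref{eq:band}, $\HH(p|U)=A+\nu+o(\e)$. Also $\HH(p|t,x,g,U)=o(\e)$. Hence
\[
\HH(t,x|g,U)\ge\HH(p|U)-\HH(g|U)-o(\e)\ge A-o(\e).
\]
Put $S^-=S_{w+2\kappa\e,b_0+2\kappa\e}$. By (S3), given $S$ this is just a small cell containing $(t,x)$. By (E2), $(t,x)$ has defect $o(\e)$ in $S^-$ over $(g,\Xi,S^-)$. Lemma \ref{lem:det}(ii) shows that
\[
Z=(\Xi,S^-,[g]_{a_0,S^-})
\]
satisfies $\HH(Z|p)\le N(w,b_0)+o(\e)$. The cost of $Z$ is at most $\HH(Z|p)$ plus the defect of $(t,x)$ in $S^-$ over $Z$. Lemma \ref{lem:sheets}(i) now gives \eqref{eq:goal}.
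\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}\label{s:conclusion}

Suppose first that $a_0>0$. Proposition \ref{prop:gain} holds with the same $a_0$ and with $\theta/2$ in place of $\theta$, since its proof uses only $\phi'(a_0)>0$. So there is a reduced ribbon $Z$ of type $(w,0)$ and cost at most $\theta$. Comparing it with the trivial ribbon in Lemma \ref{lem:unique} gives the last assertion of the theorem.

If $a_0=0$, take $f=0$. Lemma \ref{lem:fill}, with constant $U$, gives a ribbon $Z=S_{w,0}$ of cost $0$. We may take $w\le1$ because of the random shift in $\gamma_1$.

In both cases, $\HH(Z)+20-w\le\HH(p)+\theta$. By the choice of $a_0$,
\[
\HH(p)+1-a_0-\theta\le\HH(t,x,[z]_1)\le19+\HH([\gamma^0(t)]_1|t).
\]
Together these give \eqref{eq:structure}.\qed

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{thm:kakeya}}

Suppose that the theorem fails for some $k$ and $\e$. Take counterexamples with $\delta,\eta\to0$ and $K\to\infty$. Choose $T\in\mathbb T$ uniformly, with core $\gamma^0$. Let $t$ be the time coordinate of a uniform point of $Y(T)$. Then $t$ is free over $\gamma^0$. With high probability, the point lies in a $\delta$-cube in which $\bigcup Y(T)$ has density $\gtrapprox1$. Counting these cubes gives
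\[
\HH([\gamma^0(t)]_1|t)\le\HH(\gamma^0)-\e.
\]

Apply Theorem \ref{thm:structure} with $\theta=\e/3$. Its last assertion and the Remez inequality show that half of $T$ lies in the set
\[
\{(\tau,\xi,\zeta):\tau\in[0,1],\ |\xi-\gamma_S(\tau)|\lesssim\delta^w,\ |\zeta-f(\tau,\xi)|\lessapprox\rho\},\qquad S=S_{w,0}.
\]
This set is determined by $Z$, has bounded complexity, and has volume $\lessapprox\delta^{w+a_0}$. By \eqref{eq:wolff}, $\HH(\gamma^0|Z)\le2-w-a_0$. Now \eqref{eq:structure} yields $\HH(\gamma^0)\le\HH([\gamma^0(t)]_1|t)+2\e/3$, a contradiction.\qed

\subsection{Proof of Theorem \ref{thm:sharp}}

For $i=0,1$, let $j_i$ be the largest dimension of a subspace $L$ with $\rk L\le i$. Let $\mu$ be a compactly supported $s$-Frostman probability measure on $E$, and fix
\[
0<s'<\min\{(s-j_0)_+,\ 1+(s-j_1)_+,\ 2\}.
\]
Let $\mathcal B_n$ be the set of $t$ for which some $2^{ns'}$ dyadic squares of side $2^{-n}$ carry $\pi_t\mu$-mass at least $n^{-2}$. If $\hdim\pi_t(E)<s'$, then $t\in\mathcal B=\limsup\mathcal B_n$. It suffices to show that the Borel set $\mathcal B$ is null.

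\smallskip\noindent\textbf{Reduction to one parameter.}
The entries and $2\times2$ minors of $\pi_t$ span a finite-dimensional space $\mathcal V$ of analytic functions. Near any $t_0\in\Omega$ there is a finite set on which no nonzero element of $\mathcal V$ vanishes identically, and this property is stable under perturbation. Choose a polynomial path in $\Omega$ that passes through $t_0$ and close to these points. All small translates of the path give the same numbers $\rk L$. By Fubini's theorem, it suffices to treat each translate. So we assume that $t\in[0,1]$.

Nonzero elements of $\mathcal V$ vanish to bounded order. By compactness of the Grassmannian, there is $C_0\ge1$ such that
\begin{equation}\label{eq:sublevel}
\bigl|\{t:\|{\textstyle\bigwedge^{i+1}}(\pi_t|_L)\|\le r^{C_0}\}\bigr|\lesssim r
\end{equation}
for $i=0,1$, all $r>0$, and all $L$ of dimension $j_i+1$.

\smallskip\noindent\textbf{Discretization.}
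Suppose that $|\mathcal B|>0$. Then $|\mathcal B_n|\ge n^{-2}$ for infinitely many $n$. Put $\delta=2^{-n}$ and fix a small $\sigma>0$. Choose an interval $I$ of length $\delta^\sigma$ in which $\mathcal B_n$ has density $\gtrapprox1$. Sample $X$ from $\mu$ and $t$ uniformly from $I$, conditioned on $t\in\mathcal B_n$ and on $\pi_tX$ lying in the chosen squares. Round $X$ to $\delta\Z^d$. Then $t$ is free over $X$, and
\[
\HH([X]_c)\ge sc\quad(0\le c\le1),\qquad\HH([\pi_tX]_1|t)\le s'.
\]
On $I$, replace $t\mapsto\pi_tX$ by its Taylor polynomial of degree $\lceil2/\sigma\rceil$. Rescale $I$ to $[0,1]$, and apply Theorem \ref{thm:structure} with $\theta=\sigma$ to these curves, labelled by $X$.

The graph of $f(t,\cdot)$ may be steep, so we record the Euclidean dimensions of a slice of the ribbon. Let $W=\delta^w$, and let $\Lambda=\max\{1,\sup|\partial_\xi f(t,\cdot)|\}$, where the supremum is across the strip. Since $x$ is free, $\max\{1,|\partial_\xi f(t,x)|\}\approx\Lambda$. The last assertion of Theorem \ref{thm:structure} then gives $\Lambda\lessapprox\rho/\delta$. Define $0\le c_1\le c_2\le1$ by
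\[
\delta^{c_1}\approx\max\{W\Lambda,\rho\},\qquad\delta^{c_2}\approx\min\{\rho/\Lambda,W\}.
\]
Then $c_1+c_2=w+a_0$, so \eqref{eq:structure} becomes
\begin{equation}\label{eq:upper}
\HH(Z)+2-c_1-c_2\le s'+2\sigma.
\end{equation}

Given $(t,Z)$, the points $(x,z)$ lie in a set of diameter $\lessapprox\delta^{c_1}$. For $c_1<c<c_2$, we claim that those in a $\delta^c$-ball lie within $\lessapprox\delta^{c_2}+\delta^{2c-c_1}$ of a line. If $W\Lambda\le\rho$, use a vertical line. Otherwise, refine so that the points lie over one interval on which $|\partial_\xi f(t,\cdot)|$ is monotone. Their horizontal distances are then $\lessapprox(\delta^c+\rho)/\Lambda$. Since $|\partial_\xi^2f|\lesssim\Lambda/W$, Taylor's theorem bounds their distance from a tangent line by $\lessapprox\rho/\Lambda+(\delta^c+\rho)^2/(\Lambda^2W)$. This proves the claim.

\smallskip\noindent\textbf{The linear obstructions.}
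Let $0<\kappa\le\sigma/d$. We show that
\begin{equation}\label{eq:local}
\HH([X]_{c+\kappa}|Z,[X]_c)\le j_i\kappa,
\end{equation}
with $i=0$ if $0\le c\le c_1-3C_0\sigma$, and with $i=1$ if $c_1+3C_0\sigma\le c\le c_2-3C_0\sigma$.

Suppose that \eqref{eq:local} fails. Take copies $X_0,\dots,X_{j_i+1}$ of $X$ over $(t,Z,[X]_c)$. With high probability, each is at distance at least $\delta^{c+\kappa}$ from the affine span of its predecessors. So the vectors $\delta^{-c}(X_l-X_0)$ span a subspace $L$ of dimension $j_i+1$, and their wedge product has norm at least $\delta^{d\kappa}$. By the preceding paragraph, their images under $\pi_t$ lie within $\lessapprox\delta^{3C_0\sigma}$ of an $i$-dimensional subspace. Hence
\[
\|{\textstyle\bigwedge^{i+1}}(\pi_t|_L)\|\lessapprox\delta^{2C_0\sigma}.
\]
By \eqref{eq:sublevel}, this confines $t$ to a subset of $I$ of density $\lessapprox\delta^\sigma$. But $t$ is free over $(X_0,\dots,X_{j_i+1})$ by \eqref{eq:copies}. This contradicts (E3) and proves \eqref{eq:local}.

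Sum \eqref{eq:local} up to $c_1$ and up to $c_2$, and compare with $\HH([X]_c)\ge sc$. Since $j_0\le j_1$, we get
\[
\HH(Z)\ge(s-j_0)_+c_1+(s-j_1)_+(c_2-c_1)-O(\sigma).
\]
Together with \eqref{eq:upper}, this gives
\[
s'+O(\sigma)\ge c_1(s-j_0)_++(c_2-c_1)\bigl(1+(s-j_1)_+\bigr)+2(1-c_2).
\]
The right side is a convex combination of three numbers that exceed $s'$. The implicit constant depends only on $d$ and $C_0$, so we reach a contradiction for small $\sigma$.\qed

\subsection{Proofs of Theorem \ref{thm:marstrand} and Corollary \ref{cor:higher}}

In a chart of $\Sigma$, choose an analytic frame for $V$. This identifies $\Pi_V$ with an analytic family of maps to $\R^2$. A plane $L$ has $\rk L\le1$ exactly when the chart lies in $\mathcal S_{L^\perp}$. By analyticity and connectedness, all of $\Sigma$ would then lie in $\mathcal S_{L^\perp}$. Hence $\rk L=\min\{\dim L,2\}$ for all $L$. Theorem \ref{thm:sharp} gives the lower bound in Theorem \ref{thm:marstrand}, and the upper bound is trivial.

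For Corollary \ref{cor:higher}, apply Theorem \ref{thm:sharp} to the family $A\pi_t$, with parameters $(t,A)\in\Omega\times\R^{2\times m}$. Then use Fubini's theorem and $\hdim\pi_t(E)\ge\hdim A\pi_t(E)$.\qed

\end{document}
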